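\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\len}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\rank}{rank}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
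\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{On torsion divisors on Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact Shimura curve of sufficiently large genus $g$, attached to any congruence group over any totally real field. No two distinct points of $X$ differ by a torsion point of the Jacobian, and every point has infinite order relative to the Hodge class. This extends to divisors of length at most $g^\delta$. The constants are absolute, and no Riemann hypothesis is assumed.

\medskip
\noindent{\bf R\'esum\'e.} Sur toutes les courbes de Shimura compactes sauf un nombre fini, les paquets de torsion sont triviaux et aucun point n'est de torsion relativement \`a la classe de Hodge. Le corps totalement r\'eel et le niveau sont arbitraires.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of results.}

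\subsection{Torsion points on curves.}
Let $X$ be a smooth projective complex curve of genus $g\ge2$, with Jacobian $J$. Two points of $X$ lie in the same \emph{torsion packet} if their difference has finite order in $J$. Raynaud \cite{Ra} proved that packets are finite, K\"uhne \cite{Ku} bounded their size in terms of $g$, and Baker and Poonen \cite{BP} showed that only finitely many packets on $X$ have more than two elements.

These theorems do not say what the packets are. Coleman proposed to determine them for curves of arithmetic interest; see the introduction of \cite{RK}. The packet of the cusps of a Fermat curve was found in \cite{CTT}. For $X_0(p)$, Coleman, Kaskel and Ribet \cite{CKR} conjectured that the packet of the cusps contains nothing else, apart from hyperelliptic branch points. Baker \cite{Ba} and Tamagawa \cite{Ta} proved this, using Mazur's theory of the Eisenstein ideal.

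We consider the problem for compact Shimura curves. They have no cusps, and the natural origin is the Hodge class $\xi\in\Pic(X)\otimes\Q$. There are thus two questions: which pairs of points differ by torsion, and for which points $x$ does $x-\xi$ vanish? The second includes the question of which CM points have infinite order. Nekov\'a\v{r} and Schappacher \cite{NS} treated it for Heegner points of large discriminant on a modular curve, and Cornut and Vatsal \cite{CV} for CM points of large prime power conductor on a Shimura curve. In these results the curve is fixed and the CM point is taken large with respect to it.

We answer both questions for all but finitely many compact Shimura curves, with the base field and the level varying freely. We know of no published answer for an infinite family of these curves.

\subsection{A dichotomy.}\label{sec:dich}
Let $F$ be a totally real field of degree $n$, and let $B$ be a quaternion division algebra over $F$, split at exactly one real place. Write $B^+$ and $B^1$ for the groups of elements whose reduced norm is totally positive, respectively equal to $1$. For a maximal order $\OO$ and a non-zero ideal $\fm$ of $F$, put $\OO^1=\OO\cap B^1$ and $\OO^1(\fm)=\OO^1\cap(1+\fm\OO)$.

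\begin{definition}
A \emph{Shimura curve} is a quotient $X=\Gamma\backslash\HH$ of the upper half-plane by a group $\Gamma\subset B^+/F^\times$ that contains the image of some $\OO^1(\fm)$ with finite index. It is \emph{of unit type} if $\Gamma$ lies in the image of the unit group of an order.
\end{definition}

The geometric components of the Shimura varieties of $B^\times$ are of unit type. The definition also allows Atkin--Lehner quotients and all maximal cocompact arithmetic Fuchsian groups. Only finitely many Shimura curves have genus below a given bound \cite{LMR}. For $g\ge2$ one has $n\ll\log g$, and the difficulty of our problem depends on the ratio of these two quantities.

{\bf First case.} The ratio $(\log g)/n$ is large, as happens when $F$ is fixed and $g\to\infty$. A prime above a small rational prime $p$ has norm at most $p^n$. Its Hecke correspondence therefore has degree much smaller than $g$.

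{\bf Second case.} The ratio $(\log g)/n$ is bounded. Class field towers give infinitely many such curves. Now $p^n$ may exceed $g$, and the curve may have bad reduction at every prime of small norm. The generalized Riemann hypothesis would supply small good primes. Unconditional bounds for the least prime ideal by a large power of the discriminant, as in \cite{KNW}, do not suffice.

\subsection{Main result.}
The \emph{length} of a divisor $D=\sum a_x x$ is $\len D=\sum|a_x|$.

\begin{theorem}\label{th:main}
There are absolute constants $\delta>0$ and $g_0$ with the following property. Let $X$ be a Shimura curve of genus $g\ge g_0$, and let $D$ be a non-zero divisor on $X(\C)$ with $\len D\le g^\delta$. Then
\begin{equation}\label{eq:main}
 D-(\deg D)\,\xi\ne0\quad\text{in } J(\C)\otimes\Q .
\end{equation}
If $X$ is of unit type, this holds for $\len D\le g^{1/3}$.
\end{theorem}

Taking $D=x-y$ and $D=x$ answers the two questions.

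\begin{corollary}\label{cor:packets}
On all but finitely many Shimura curves, every torsion packet is a single point, and $x-\xi\neq0$ for every point $x$. In particular all CM points on these curves have infinite order.
\end{corollary}

In the first case of the dichotomy, much longer divisors are allowed.

\begin{theorem}\label{th:long}
There is an absolute constant $C$ such that, on every Shimura curve of genus $g\ge2$, the conclusion \eqref{eq:main} holds whenever
\[
 0<\len D<g\,\Bigl(\frac{C\log g}{n}\Bigr)^{-2n}.
\]
\end{theorem}

\begin{remark}
Every point of $J$ is represented by a divisor of length at most $2g$. So Theorem~\ref{th:long} is optimal up to a factor $g^{o(1)}$ when $(\log g)/n\to\infty$.
\end{remark}

\begin{remark}
Exceptions exist in small genus. The branch points of a hyperelliptic Shimura curve differ by torsion, and so do the flexes of the Klein quartic. Compactness is needed because of the Manin--Drinfeld theorem.
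\end{remark}

\begin{remark}
A different line of work bounds the ramification of torsion packets; see \cite{Ta} and the recent paper of Minamide \cite{Mi}. We use no such bound, and no information about Eisenstein ideals or the fibres of bad reduction.
\end{remark}

\subsection{The plan of the proof.}
At a good prime of norm $q$, the Eichler--Shimura relation gives an operator $\eta=\sigma^2-T\sigma+qS$, where $\sigma$ is a Frobenius element. It kills the torsion of order prime to $q$. The product of two such operators, of different residue characteristics, kills all torsion. It thus turns a short torsion divisor into a short principal divisor, which must be zero because the gonality is large. But $\eta$ is injective on divisors, since Galois orbits are finite while Hecke translates spread out along a tree. This yields the inequality $\len D\gg g/(qq')$ of Proposition~\ref{prop:short}.

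It remains to find two good primes with $qq'\le g^{1-\delta}$. This is Proposition~\ref{prop:primes}, the main point of the paper. In the second case of the dichotomy we show that, outside any set of $O(n)$ primes, there is a prime of norm at most
\[
 e^{o(n)}\,(4\pi e^\gamma)^{-n/2}\sqrt d ,
\]
where $d$ is the discriminant of $F$ and $\gamma$ is Euler's constant. Otherwise the theta function of $F$ would be governed by a finite Euler product, and this contradicts its functional equation. The bound improves when the excluded primes have small norm. That improvement is what lets us treat Atkin--Lehner quotients.

\begin{remark}
Attacking torsion points through relations among their Galois conjugates goes back to Lang \cite{La}; see also \cite{Ba,RK}. For \emph{rational} torsion on modular Jacobians, the comparison of the Eichler--Shimura operator with the gonality is used by Derickx, Kamienny, Stein and Stoll \cite{DKSS} and by Derickx and Stoll \cite{DS}. Our area estimates follow Borel \cite{Bo}. Monotonicity of theta functions was used by Skoruppa \cite{Sk} to bound regulators, and limits of normalized zeta functions were studied by Tsfasman and Vl\u{a}du\c{t} \cite{TV}.
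\end{remark}

\subsection{Mordell--Weil ranks.}
Theorem~\ref{th:main} has two consequences for ranks. The second applies to CM points, which are defined over abelian extensions of CM fields.

\begin{corollary}
Let $X$ be a Shimura curve of sufficiently large genus, with a model over a number field $k$.
\begin{enumerate}
\item[(i)] If $k'/k$ is finite and $X(k')\ne X(k)$, then $\rank J(k')>\rank J(k)$.
\item[(ii)] Suppose that $\xi$ is defined over $k$ and that $k(x)/k$ is abelian of degree $N$. For every integer $1\le m\le\min(N,g^\delta/2)$, the conjugates of $x-\xi$ span a $\Q$-vector space of dimension at least $m\log(N/m)/\log(2m+1)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Let $x\in X(k')$ have a conjugate $x'\ne x$ over $k$. If a non-zero multiple of $(2g-2)x-K_X$ lay in $J(k)$, then $x'-x$ would be torsion.

(ii) Let $\Xi$ be the set of characters of $\Gal(k(x)/k)$ that occur in the span. It is Galois stable, and the dimension is $\rho=|\Xi|$. By Theorem~\ref{th:main}, distinct $m$-element subsets $Y$ of the Galois group give distinct sums $\sum_{\tau\in Y}\tau(x-\xi)$. Hence they give distinct vectors $(\sum_{\tau\in Y}\chi(\tau))_{\chi\in\Xi}$. These vectors lie in a real space of dimension $\rho$ and have sup norm at most $m$. They are at distance at least $1$ from one another, because a non-zero algebraic integer has a conjugate of modulus at least $1$. Comparing volumes gives $(N/m)^m\le\binom Nm\le(2m+1)^\rho$.
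\end{proof}

\subsection{Open problems.}
We do not determine the finite list of exceptional curves. The appendix uses a compactness argument, and we have not computed $g_0$. It would also be interesting to know whether the N\'eron--Tate height of $x-\xi$ is bounded below by a positive absolute constant on all Shimura curves of large genus.

\subsection{Notation.}
We write $d$, $h$ and $R$ for the discriminant, class number and regulator of $F$. The hyperbolic area of $X$ is $A$, and $\LL=\log(A+2)$. Implied constants are absolute unless indicated otherwise.

\subsection{Organization.}
Section~\ref{sec:back} collects the known results that we use. Section~\ref{sec:short} deduces the two theorems from Proposition~\ref{prop:primes}. Section~\ref{sec:primes} proves that proposition from a lemma on prime ideals, which is established in the appendix.

\section{Background: Shimura curves and zeta functions.}\label{sec:back}

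\subsection{The norm one cover.}\label{sec:cover}
Let $\Gamma^1$ be the group of elements of $B^1$ whose image lies in $\Gamma$. It contains $-1$. It stabilizes a lattice in $B$, so we may and do choose the maximal order $\OO$ to contain it. Put
\[
 X^1=\Gamma^1\backslash\HH,\qquad I=[\OO^1:\Gamma^1].
\]
Let $w$ be the degree of $X^1\to X$. It is the order of the image of $\Gamma$ in $F^\times/F^{\times2}$ under the reduced norm.

Let $K=\prod K_\fp$, with $K_\fp=\OO_\fp^\times$. Let $K^1=\prod K^1_\fp$ be its norm one subgroup, and $K(\fm)$ its principal congruence subgroup of level $\fm$. By strong approximation, the closure $H$ of $\Gamma^1$ in $K^1$ is open of index $I$, and $\Gamma^1=\OO^1\cap H$. Let $\fD$ be the set of finite primes ramified in $B$.

\begin{definition}
A prime $\fp$ is \emph{good} if $\fp\notin\fD$ and $K^1_\fp\subset H$. Otherwise it is \emph{bad}. We write $\fn$ for the product of the bad primes.
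\end{definition}

\subsection{Area and gonality.}
The volume formula for $\OO^1$ (see \cite{Bo}) shows that the area of $X^1$ is
\begin{equation}\label{eq:vol}
 wA=\frac{8\pi\,d^{3/2}\zeta_F(2)}{(4\pi^2)^n}\;I\prod_{\fp\in\fD}(\N\fp-1).
\end{equation}
By \cite[Lemma 3.3]{BGLS},
\begin{equation}\label{eq:degree}
 n\ll\LL .
\end{equation}
The first non-zero Laplace eigenvalue $\lambda_1$ of a Shimura curve is at least $3/16$ \cite{Vi}. The gonality satisfies $\lambda_1A\le8\pi\gon(X)$ \cite{Zo,Ab}. Hence every Shimura curve satisfies
\begin{equation}\label{eq:gon}
 \gon(X)\ge\frac{3A}{128\pi}.
\end{equation}
Since $\gon(X)\le g+1$ and $A\ge4\pi(g-1)$, we have $A\asymp g$ for $g\ge2$.

\subsection{The Hodge class.}
If $e_x$ denotes the ramification index of $\HH\to X$ above $x$, then
\[
 \xi=\frac{2\pi}{A}\Bigl(K_X+\sum_x(1-e_x^{-1})\,x\Bigr)\in\Pic(X)\otimes\Q .
\]
This class has degree $1$. Its pull-back to $X^1$ is $w$ times the Hodge class of $X^1$.

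\subsection{The Eichler--Shimura relation.}\label{sec:ES}
For the following facts see \cite{Sh}, \cite[\S10]{Ca} and \cite[\S1]{Ne}, and \cite[\S3.5]{CV} for Hodge classes. An open subgroup $U\subset K$ defines a smooth projective curve $M$ over $F$ with
\[
 M(\C)=B^+\backslash\HH\times\widehat B^\times/U .
\]
Here $\widehat B^\times$ is the group of finite ideles of $B$, and $F\subset\Qb\subset\C$ through the split real place. The group $\Gal(\Qb/F)$ permutes the geometric components $c$ of $M$ transitively, through an abelian quotient. In particular they all have the same gonality. It permutes their Hodge classes $\xi_c$ in the same way.

Suppose that $\fp\notin\fD$ and $K_\fp\subset U$. Let $q=\N\fp$, let $p$ be the residue characteristic, and let $\sigma\in\Gal(\Qb/F)$ be a Frobenius element at $\fp$. Let $\varpi\in F_\fp$ be a uniformizer or the inverse of one, according to the sign convention for the canonical model. Right translation by $K_\fp\,\mathrm{diag}(\varpi,1)K_\fp$ defines a correspondence $T$ of degree $q+1$. Right translation by $\varpi$ defines an automorphism $S$ of finite order. These commute and are defined over $F$. Put
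\[
 \eta=\sigma^2-T\sigma+qS ,
\]
acting on divisors and divisor classes of $M_{\Qb}$. The Eichler--Shimura relation on the $\ell$-adic Tate modules, $\ell\ne p$, says that
\begin{equation}\label{eq:ES}
 \eta\text{ kills every torsion class of order prime to }p .
\end{equation}
Moreover $T\xi_c=(q+1)\xi_{\sigma c}$ and $S\xi_c=\xi_{\sigma^2c}$, so that
\begin{equation}\label{eq:hodge}
 \eta\,\xi_c=0 .
\end{equation}

\begin{lemma}\label{lem:model}
If $\fp$ and $\fp'$ are good, there is an open subgroup $U\subset K$ containing $K_\fp K_{\fp'}$ such that $X^1$ is a component of $M(\C)$.
\end{lemma}

\begin{proof}
The group $\Gamma^1$ contains $\OO^1(\fm_0)$ for some ideal $\fm_0$ divisible only by bad primes. By Chevalley's theorem \cite{Ch}, a subgroup of finite index in the units of $F$ contains a congruence subgroup whose modulus is prime to any given ideal. So there is a multiple $\fm$ of $\fm_0$, prime to $\fp\fp'$, such that every unit $\equiv1\bmod\fm$ is the square of a unit $\equiv1\bmod\fm_0$. Put $U=\Gamma^1K(\fm)$. If $b\in B^+\cap K(\fm)$, its reduced norm is such a square $\epsilon^2$, and $b/\epsilon\in\OO^1(\fm_0)$. Hence $B^+\cap U$ and $\Gamma^1$ agree modulo the centre.
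\end{proof}

\subsection{The theta function of $F$.}\label{sec:theta}
Put $G(s)=\pi^{-s/2}\Gamma(s/2)$. Then
\[
 G(1)=1,\qquad G(2)=\frac1\pi,\qquad \frac{G'}{G}(1)=-\frac12\log(4\pi e^\gamma).
\]
The function $\Lambda(s)=d^{s/2}G(s)^n\zeta_F(s)$ satisfies $\Lambda(s)=\Lambda(1-s)$. Its only poles are simple ones at $0$ and $1$, and its residue at $1$ is $\lambda=2^{n-1}hR$.

Let $k(y)$ be the multiplicative convolution of $n$ copies of $2e^{-\pi y^2}$. It is positive and decreasing, with Mellin transform $G(s)^n$. Summing over non-zero integral ideals, put
\[
 \Theta(t)=\sum_{\mathfrak a}k\Bigl(\frac{\N\mathfrak a}{t\sqrt d}\Bigr),\qquad \phi(t)=\lambda+\Theta(t).
\]
Then $\Lambda(s)=\int_0^\infty\Theta(t)t^{-s}\,dt/t$ for $s>1$. Mellin inversion and a shift of contour give Hecke's identity
\begin{equation}\label{eq:FE}
 \phi(t)=t\,\phi(1/t).
\end{equation}
Since $\phi$ is increasing, $\phi(t)/t$ is decreasing. Also $\Theta(t)\ge\lambda(t-1)$, and integrating over $t\ge1$ gives $\lambda\le s(s-1)\Lambda(s)$ for $s>1$. Totally real fields satisfy $R\gg2^n$, by Zimmert \cite[Satz 3]{Zi} or Friedman \cite{Fr}. Therefore
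\begin{equation}\label{eq:class}
 h\ll4^{-n}d^{s/2}G(s)^n\zeta_F(s)\qquad(1<s\le2).
\end{equation}

\section{The length of a torsion divisor.}\label{sec:short}

\subsection{Injectivity on divisors.}

\begin{lemma}\label{lem:inj}
In the setting of \S\ref{sec:ES}, the operator $\eta$ is injective on divisors of $M_{\Qb}$.
\end{lemma}

\begin{proof}
Suppose that $\eta D=0$ and $D\ne0$. Then $TD=(\sigma+qS\sigma^{-1})D$. As the operators commute, $T^jD=(\sigma+qS\sigma^{-1})^jD$ for all $j\ge0$. Galois orbits are finite and $S$ has finite order, so all the divisors $T^jD$ are supported in one finite set. We show that this is impossible.

Fix a point $[z,b]$ in the support of $D$, and let $\Omega$ be the set of points obtained by varying the component of $b$ at $\fp$. Both $\Omega$ and its complement are stable under $T$. We have
\[
 \Omega=\Delta\backslash \mathrm{GL}_2(F_\fp)/K_\fp ,
\]
where $\Delta$ is a subgroup of the stabilizer of $z$ in $B^+$. That stabilizer is $F^\times$ or the multiplicative group of a quadratic extension of $F$. So $\Delta$ lies in a maximal torus of $\mathrm{GL}_2(F_\fp)$. It therefore preserves a subtree $\mathcal A$ of the Bruhat--Tits tree that is a vertex, an edge or an apartment. The distance to $\mathcal A$ defines a function on $\Omega$, which we call the level.

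Let $x\in\Omega$ be a point of the support of $D$ of maximal level $l$. Since $q+1\ge3$, some point $y$ of $Tx$ has level $l+1$. A vertex of level $l+1$ has exactly one neighbour of level at most $l$. Moreover a coset in $\mathrm{GL}_2(F_\fp)/K_\fp$ is determined by its vertex and the valuation of its determinant. It follows that $x$ is the only point of level at most $l$ whose image under $T$ contains $y$. Thus $y$ occurs in $TD$ with a non-zero coefficient. By induction $T^jD$ contains a point of level $l+j$ for every $j$, which is the desired contradiction.
\end{proof}

\subsection{Comparison with the gonality.}
Call $(\fp,\fp')$ a \emph{good pair} if both primes are good and their residue characteristics $p,p'$ differ. We write $q,q'$ for their norms.

\begin{proposition}\label{prop:short}
Let $(\fp,\fp')$ be a good pair, and let $D\ne0$ be a divisor on $X(\C)$ whose class in $\Pic(X)\otimes\Q$ is $(\deg D)\xi$. Then
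\[
 \len D\ge\frac{3A}{512\pi\,(q+1)(q'+1)} .
\]
\end{proposition}

\begin{proof}
Pull-back to $X^1$ preserves the hypothesis and multiplies both the length and the area by $w$. So we may assume that $X=X^1$. By Lemma~\ref{lem:model}, it is a component $c$ of a curve $M$ carrying operators $\eta$ and $\eta'$ at $\fp$ and $\fp'$, with Frobenius elements $\sigma$ and $\sigma'$.

For some integer $m\ge1$, the divisor $mD$ is linearly equivalent to a divisor defined over $\Qb$ that represents $m(\deg D)\xi$. With the coefficients of $D$ fixed, this is a closed condition over $\Qb$ on the tuple of distinct points in its support. By the Nullstellensatz we may assume that these points are algebraic.

Put $Q=4(q+1)(q'+1)$. Then $\len{\eta'\eta E}\le Q\len E$ for every divisor $E$ on $M_{\Qb}$. A non-zero principal divisor has length at least $2\gon(X)$. Together with Lemma~\ref{lem:inj}, this gives:
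\begin{equation}\label{eq:zero}
 \text{if $\eta'\eta E$ is principal and $Q\len E<2\gon(X)$, then $E=0$.}
\end{equation}
If the class of $E$ is torsion, then by \eqref{eq:ES} the class of $\eta E$ has $p$-power order. It is then killed by $\eta'$, so $\eta'\eta E$ is principal.

Suppose now that $Q\len D<\gon(X)$. For $i,j\ge0$ put
\[
 E_{ij}=\sigma^i\sigma'^jD-\sigma'^j\sigma^iD .
\]
Its class is torsion, because the Galois action on the Hodge classes is abelian. Its length is at most $2\len D$, so $E_{ij}=0$ by \eqref{eq:zero}. Consequently $\eta'\eta D=\eta\eta'D$.

By \eqref{eq:hodge}, the classes of $\eta D$ and $\eta'D$ are torsion. By \eqref{eq:ES}, the class of $\eta'(\eta D)$ has $p'$-power order and that of $\eta(\eta'D)$ has $p$-power order. These divisors are equal, so they are principal. Now \eqref{eq:zero} gives $D=0$, a contradiction. Hence $Q\len D\ge\gon(X)$, and we conclude by \eqref{eq:gon}.
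\end{proof}

\subsection{Conclusion.}
Put $\theta=2/3$ if $X$ is of unit type, and $\theta=1$ otherwise.

\begin{proposition}\label{prop:primes}
There are absolute constants $C_0$ and $\delta>0$ such that:
\begin{enumerate}
\item[(i)] every Shimura curve has a good pair with $q,q'\le(C_0\LL/n)^n$;
\item[(ii)] every Shimura curve of sufficiently large area has a good pair with $qq'\le A^{\theta-2\delta}$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:long}]
Suppose that $D\ne0$ violates \eqref{eq:main}. Recall that $A\asymp g$. Proposition~\ref{prop:short} and part (ii) give $\len D\gg g^{1-\theta+2\delta}$. Hence $\len D>g^{1-\theta+\delta}$ for large $g$, which proves Theorem~\ref{th:main}. Part (i) gives $\len D\gg g(C_0\LL/n)^{-2n}$, which proves Theorem~\ref{th:long} for $C$ large enough.
\end{proof}

\section{Good primes of small norm.}\label{sec:primes}

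\subsection{A lower bound for the area.}
Let $\Sigma$ be the set of primes $\fp\notin\fD$ at which the reduced norm of some element $b\in\Gamma$ has odd valuation. Such an element normalizes $\Gamma^1$, and it moves the vertex of the tree at $\fp$ that corresponds to $\OO_\fp$. So $\Gamma^1$ fixes this vertex and another one, and hence an edge issuing from the first. By strong approximation,
\[
 I\ge\prod_{\fp\in\Sigma}(\N\fp+1)\ge3^{|\Sigma|},\qquad\text{and so}\qquad 2^{-|\Sigma|}I\ge I^{1/3}.
\]

Consider the group of totally positive classes in $F^\times/F^{\times2}$ with even valuation everywhere. It maps to the ideal class group, and the kernel consists of classes of totally positive units. Its order is therefore at most $2^{n-1}h$. It follows that $w\le2^{|\fD|+|\Sigma|+n-1}h$.

Let $\nu\le n$ be the number of primes of norm $2$ in $\fD$, and put
\[
 W=2^{-|\Sigma|}I\prod_{\fp\in\fD,\ \N\fp\ge3}\frac{\N\fp-1}{2}\ \ge\ I^{1/3}.
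\]
From \eqref{eq:vol} and \eqref{eq:class} we obtain, for $1<s\le2$,
\begin{equation}\label{eq:area}
 A\gg 2^{-\nu}\,W\,\frac{d^{(3-s)/2}}{(2\pi^2G(s))^n}\cdot\frac{\zeta_F(2)}{\zeta_F(s)} .
\end{equation}
Taking $s=2$ gives $A\gg(4\pi)^{-n}W\sqrt d$. With \eqref{eq:degree}, this shows that
\begin{equation}\label{eq:size}
 \log d+\log W\ll\LL .
\end{equation}
If $X$ is of unit type, the reduced norms of elements of $\Gamma$ are represented by totally positive units. Then $w\le2^{n-1}$, and
\begin{equation}\label{eq:unit}
 A\ge d^{3/2}(8\pi^2)^{-n}.
\end{equation}

\subsection{The bad primes.}

\begin{lemma}\label{lem:bad}
We have $\log\N\fn\ll\LL$.
\end{lemma}

\begin{proof}
Let $\fp\notin\fD$ have norm $q\ge7$. The group $K^1_\fp=\mathrm{SL}_2(\OO_{F,\fp})$ is generated by conjugates of its upper unipotent subgroup, and it is perfect. Any non-trivial continuous complex representation contains a non-trivial character of that subgroup. The orbit of this character under the diagonal torus has at least $(q-1)/2\ge\sqrt q$ elements. So every proper open subgroup of $K^1_\fp$ has index at least $\sqrt q$. Note also that $\fp$ is bad exactly when $K^1_\fp$ acts non-trivially on $K^1/H$.

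Go through all the bad primes in some order. Select a prime if adjoining $K^1_\fp$ to the product of the factors already selected enlarges the orbits on $K^1/H$. At each stage the orbits have equal size, because the product is normal in $K^1$. Selecting a prime $\fp\notin\fD$ of norm $q\ge7$ multiplies this size by at least $\sqrt q$. So the product of the norms of these primes is at most $I^2$.

The product of all selected factors is transitive. The other factors commute with it, so their joint image acts freely and has order at most $I$. A non-trivial perfect group is not contained in a group that centralizes it. Hence, if we adjoin the unselected factors one at a time, each bad prime $\fp\notin\fD$ of norm $q\ge7$ multiplies the order of the image by at least $\sqrt q$. The product of the norms of these primes is again at most $I^2$.

The primes of $\fD$ of norm at least $7$ contribute at most $W^2$ to $\N\fn$. The primes of norm less than $7$ contribute at most $30^n$. Thus $\N\fn\le30^nI^4W^2\le30^nW^{14}$, and we conclude by \eqref{eq:degree} and \eqref{eq:size}.
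\end{proof}

\subsection{The first case.}\label{sec:first}
Suppose that every prime of $F$ above the rational prime $p$ is bad. Then $p$ divides the product of $\fn$ and the different, so $p^n$ divides $d\,\N\fn$. By \eqref{eq:size} and Lemma~\ref{lem:bad}, the sum of $\log p$ over all such $p$ is $O(\LL/n)$. By Chebyshev's estimate and \eqref{eq:degree}, there are two other rational primes of size $O(\LL/n)$. Choosing a good prime above each proves Proposition~\ref{prop:primes}(i).

In particular there is an absolute constant $C_1$ such that, if $\log A\ge C_1n$, some good pair satisfies $qq'\le A^{1/2}$.

\subsection{The second case.}
The following lemma is proved in the appendix.

\begin{lemma}\label{lem:small}
Consider a sequence of totally real fields with $n\to\infty$ and $\log d=O(n)$. In each, let $P$ be a set of $O(n)$ prime ideals, and let $q_P$ be the least norm of a prime outside $P$. Then
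\[
 q_P\le e^{o(n)}\,\frac{\sqrt d}{(4\pi e^\gamma)^{n/2}}\prod_{\fq\in P}\N\fq^{-1/(\N\fq-1)} .
\]
\end{lemma}

We write $\zeta_P(s)=\prod_{\fq\in P}(1-\N\fq^{-s})^{-1}$.

\begin{proof}[Proof of Proposition~\ref{prop:primes}(ii)]
We claim that if $A$ is large and $\log A<C_1n$, then some good pair satisfies
\begin{equation}\label{eq:claim}
 qq'\le\max\bigl(A^{1/2},\ 0.9^nA^\theta\bigr).
\end{equation}
Together with \S\ref{sec:first}, this proves (ii) with $2\delta=\min(1/6,\,C_1^{-1}\log(10/9))$.

Suppose that \eqref{eq:claim} fails for every good pair along a sequence of such curves with $A\to\infty$. Then $n\to\infty$, and $\log d=O(n)$ by \eqref{eq:size}. Let $\fp$ be a good prime of least norm. Let $P$ consist of the bad primes and the primes with the same residue characteristic as $\fp$. By Lemma~\ref{lem:bad}, $|P|=O(n)$. Let $\fp'$ be a prime of least norm outside $P$. Then $(\fp,\fp')$ is a good pair with $q\le q'=q_P$, and Lemma~\ref{lem:small} gives
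\begin{equation}\label{eq:upper}
 qq'\le e^{o(n)}\,\frac{d}{(4\pi e^\gamma)^{n}}\prod_{\fq\in P}\N\fq^{-2/(\N\fq-1)} .
\end{equation}

For curves of unit type, \eqref{eq:unit} gives $A^{2/3}\ge d\,(8\pi^2)^{-2n/3}$. Since $(8\pi^2)^{2/3}<18.5$ and $4\pi e^\gamma>22.3$, we get $qq'\le0.9^nA^{2/3}$ for large $n$. So we may assume that $\theta=1$ along the sequence.

The failure of \eqref{eq:claim} implies $q_P>A^{1/4}\to\infty$. At most $n$ primes have any given norm. Hence for fixed $s>1$ we have $\zeta_F(s)=e^{o(n)}\zeta_P(s)$. Insert this in \eqref{eq:area}, together with $W\ge1$ and $\zeta_F(2)\ge\zeta_P(2)$. Because $\log d$ and $|P|$ are $O(n)$, replacing $s$ by $1$ in the resulting expression changes its logarithm by $O((s-1)n)$. Since $s>1$ may be taken arbitrarily close to $1$, we obtain
\begin{equation}\label{eq:lower}
 A\ge e^{-o(n)}\,\frac{d}{(2\pi^2)^n}\;2^{-\nu}\prod_{\fq\in P}\frac{\N\fq}{\N\fq+1}.
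\end{equation}

Compare the local factors in \eqref{eq:upper} and \eqref{eq:lower}. For $x\ge2$ we have $x^{-2/(x-1)}\le x/(x+1)$, since $\log(1+1/x)\le1/x\le2\log x/(x-1)$. For $x=2$ we even have $\frac14\le\frac12\cdot\frac23$. This absorbs the factor $2^{-\nu}$, because $\fD\subset P$. Therefore
\[
 \frac{qq'}{A}\le e^{o(n)}\Bigl(\frac{\pi}{2e^\gamma}\Bigr)^n .
\]
As $\pi/(2e^\gamma)<0.89$, the inequality \eqref{eq:claim} holds for large $n$. This is a contradiction.
\end{proof}

\section{Appendix: the least prime outside a given set.}
We prove Lemma~\ref{lem:small}, with the notation of \S\ref{sec:theta}. It suffices to show that every subsequence has a further subsequence along which the bound holds. So we may pass to subsequences freely.

\subsection{The contribution of $P$.}
Summing over the integral ideals $\mathfrak b$ whose prime factors all lie in $P$, put
\[
 \kappa(y)=\sum_{\mathfrak b}k\Bigl(\frac{y\,\N\mathfrak b}{\sqrt d}\Bigr).
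\]
This function is positive and decreasing. For $s>0$ we define $L_n(s)$ by
\[
 \int_0^\infty\kappa(y)y^s\frac{dy}y=d^{s/2}G(s)^n\zeta_P(s)=e^{nL_n(s)} .
\]
Restricting the integral to $(0,y)$ gives
\begin{equation}\label{eq:point}
 \kappa(y)\le s\,y^{-s}e^{nL_n(s)}\qquad(s,y>0).
\end{equation}

The functions $\frac1n\log\zeta_P$ are holomorphic and locally uniformly bounded on $\operatorname{Re}s>0$. By Montel's theorem we may assume that $L_n$ converges, with its derivatives, to
\[
 L(s)=as+\log G(s)+z(s).
\]
Here $a\ge0$, and $z$ is real analytic, convex and non-increasing on $(0,\infty)$. Thus $L''>0$, and $L'$ maps $(0,\infty)$ onto $\R$. Write $v\mapsto s(v)$ for its inverse, and put
\[
 \Psi(v)=L(s(v))-v\,s(v).
\]
Then $\Psi$ is real analytic on $\R$ and $\Psi'(v)=-s(v)$. In particular $\Psi$ is strictly concave.

\begin{lemma}\label{lem:ldp}
For every real $v$, we have $\frac1n\log\kappa(e^{nv})\to\Psi(v)$.
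\end{lemma}

\begin{proof}
This is Cram\'er's tilting argument. The upper bound is \eqref{eq:point} with $s=s(v)$. For the lower bound, keep $s=s(v)$ and fix $\beta>0$. The part of $\int\kappa(y)y^s\,dy/y$ where $y>e^{n(v+\beta)}$ is at most $e^{-n\tau(v+\beta)}e^{nL_n(s+\tau)}$, for any $\tau>0$. For small fixed $\tau$ this is $o(e^{nL_n(s)})$, because $L'(s)=v$. The part where $y<e^{n(v-\beta)}$ is treated likewise, using $s-\tau$. So for large $n$,
\[
 \tfrac12e^{nL_n(s)}\le s^{-1}\,\kappa(e^{n(v-\beta)})\,e^{ns(v+\beta)} .
\]
Hence $\liminf\frac1n\log\kappa(e^{n(v-\beta)})\ge\Psi(v)-\beta s(v)$. Replace $v$ by $v+\beta$ and let $\beta\to0$.
\end{proof}

\subsection{The contribution of the other primes.}
We have
\[
 e^{nL_n'(1)}=\frac{\sqrt d}{(4\pi e^\gamma)^{n/2}}\prod_{\fq\in P}\N\fq^{-1/(\N\fq-1)} .
\]
If Lemma~\ref{lem:small} is false, we may therefore assume that, for some $\varepsilon>0$,
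\begin{equation}\label{eq:absurd}
 \log q_P\ge n\,(L'(1)+3\varepsilon).
\end{equation}
Factoring each ideal into its parts inside and outside $P$ gives
\[
 \phi(t)=\lambda+\kappa(1/t)+\Theta^*(t),\qquad \Theta^*(t)=\sum_{\mathfrak c}\kappa(\N\mathfrak c/t).
\]
Here $\mathfrak c$ runs over the integral ideals other than $(1)$ that are prime to $P$. They all have norm at least $q_P$.

\begin{lemma}\label{lem:tail}
Under \eqref{eq:absurd}, we have $\Theta^*(t)=o(\phi(t))$ uniformly for $0<t\le e^{\varepsilon n}$.
\end{lemma}

\begin{proof}
Fix $1<s<s'$ with $L'(s')<L'(1)+\varepsilon$, and put $\alpha=(s'-s)\varepsilon/2$. Let $y\ge e^{n(L'(1)+2\varepsilon)}$. By convexity, for large $n$,
\begin{equation}\label{eq:gain}
 y^{s-s'}e^{nL_n(s')}\le e^{-\alpha n}e^{nL_n(s)} .
\end{equation}
The left side bounds $\int_y^\infty\kappa(r)r^s\,dr/r$. So for large $n$ at least half of the Mellin integral at $s$ comes from $(0,y)$. That is,
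\[
 y^{-s}e^{nL_n(s)}\le2\int_0^1\kappa(yr)\,r^s\frac{dr}r .
\]
Combining this with \eqref{eq:point} at $s'$ and with \eqref{eq:gain}, we get
\[
 \kappa(y)\le2s'e^{-\alpha n}\int_0^1\kappa(yr)\,r^s\frac{dr}r .
\]
By \eqref{eq:absurd}, this applies to $y=\N\mathfrak c/t$ for every $\mathfrak c$. Sum over $\mathfrak c$. Since $\phi(t)/t$ is decreasing, we have $\Theta^*(t/r)\le\phi(t/r)\le\phi(t)/r$ for $r\le1$. Hence
\[
 \Theta^*(t)\le\frac{2s'}{s-1}\,e^{-\alpha n}\phi(t).\qedhere
\]
\end{proof}

\subsection{The functional equation.}
Fix $0<u<\varepsilon$. By Lemma~\ref{lem:tail}, the identity \eqref{eq:FE} at $t=e^{nu}$ becomes
\[
 \lambda+\kappa(e^{-nu})\sim e^{nu}\bigl(\lambda+\kappa(e^{nu})\bigr).
\]
The term $\lambda$ on the left is negligible compared with the right side. We may assume that $\frac1n\log\lambda$ tends to a limit $\mu\in[-\infty,\infty]$. Lemma~\ref{lem:ldp} then gives $\mu<\infty$ and
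\[
 \Psi(-u)=u+\max\bigl(\mu,\Psi(u)\bigr)\qquad(0<u<\varepsilon).
\]

If $\mu>\Psi(u)$ at some point of this interval, then $\Psi$ is affine on an interval. This contradicts strict concavity. Hence $\Psi(-u)=u+\Psi(u)$ on $(0,\varepsilon)$, and then on all of $\R$ by analyticity. Differentiating gives
\[
 s(u)+s(-u)=1\qquad(u\in\R).
\]
But $s(-u)>0$, and $s(u)\to\infty$ as $u\to+\infty$. So \eqref{eq:absurd} is impossible. This proves Lemma~\ref{lem:small}, and completes the proofs of Proposition~\ref{prop:primes} and Theorem~\ref{th:main}. \qed

\end{document}
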